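# The Lenard–Balescu law for Newtonian particles holds up to time $N^{1/3}$ and can fail there

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ Newtonian particles on the torus with a smooth mean-field interaction and no noise. For every Penrose-stable homogeneous Schwartz distribution, we prove correlation bounds of optimal order in $N$ and derive the nonlinear Lenard–Balescu correction, for times up to $N^{1/3-\gamma}$. Both were known only for logarithmic times. For a tagged particle at equilibrium we prove the Lenard–Balescu law for all $1\ll t\ll N^{1/3}$. We then show that this range is optimal: at times $\tau N^{1/3}$, echoes change the diffusion rate at leading order.

## 1. Introduction and results

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge1$, and let $W(x)=\sum_{k\ne0}W_ke^{ik\cdot x}$ be real, even and smooth. Consider

$$\dot X_j=V_j,\qquad \dot V_j=-\frac1N\sum_{l=1}^N\nabla W(X_j-X_l),\qquad (X_j,V_j)(0)=(x_j,v_j). \tag{1.1}$$

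Let $f(v)$ be a Schwartz probability density and $\hat f(\eta)=\int e^{-i\eta\cdot v}f\,dv$. Its dielectric function is

$$\varepsilon_k(\omega)=1+W_k|k|^2\int_0^\infty u\hat f(ku)e^{i\omega u}du=1+W_k\int\frac{k\cdot\nabla f(v)}{\omega-k\cdot v+i0}\,dv .$$

We call $f$ *stable* if $\varepsilon_k(\omega)\neq0$ for all $k\ne0$ and $\operatorname{Im}\omega\ge0$. Lenard–Balescu theory predicts that the velocity distribution changes at the rate $N^{-1}\mathrm{LB}(f)$, where

$$\mathrm{LB}(f)=\nabla\cdot\int B(v,v_*)\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)dv_*,$$

$$B(v,v_*)=\pi\sum_k k\otimes k\,W_k^2\,\frac{\delta_0(k\cdot(v-v_*))}{|\varepsilon_k(k\cdot v)|^2}.$$

We ask for how long this prediction is correct for (1.1).

### Best previous results

* **Away from equilibrium.** Duerinckx [D] bounded $q$-particle correlations by $C_qe^{C_qt}N^{1-q}$. He derived the correction for $t\ll(\log N)^{1-\gamma}$, for small positive definite $W$. He calls the extension of the correlation bounds to much longer times a major open problem.
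* **Tagged particle at equilibrium.** Duerinckx and Saint-Raymond [DS] derived the linear law at high temperature for $t\sim N^r$, $r<1/18$. They left open whether resonances matter at later times. According to [DL], this is the best result for (1.1), and it could be improved at best to $r<1/4$.
* **Simplified models.** The kinetic time $t\sim N$ has been reached for a truncated hierarchy with added diffusion [DL], and for a non-interacting background in a large box [BL]. The paper [BL] also points to $N^{1/3}$ as the time at which trajectories stop being nearly straight.
* **Stability.** Caglioti and Rousset [CR] proved that certain stable states persist for polynomial times, such as $N^{1/8}$, without identifying the correction.

### New results

In Theorems 1 and 2, $f$ is stable and $\gamma>0$. The initial data are independent, with $x_j$ uniform and $v_j$ of density $f$. There is no sign or smallness condition on $W$. Let $\mu_t$ be the empirical measure. Constants do not depend on $N$ or on time.

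**Theorem 1 (correlations).** Let $q\ge2$, and let $\varphi_1,\dots,\varphi_q$ be Schwartz functions on $\mathbb T^d\times\mathbb R^d$. For $1\le T\le N^{1/3-\gamma}$ and $t_i\in[0,T]$, the joint cumulant satisfies
$$\big|\kappa\big(\langle\varphi_1,\mu_{t_1}\rangle,\dots,\langle\varphi_q,\mu_{t_q}\rangle\big)\big|\le C\,T^{q-2}N^{1-q}.$$

**Theorem 2 (nonlinear correction).** Let $\varphi(v)$ be Schwartz and $D>0$. For $1\le t\le N^{1/3-\gamma}$,
$$\Big|N\frac d{dt}\mathbb E\varphi(V_1(t))-\int\varphi\,\mathrm{LB}(f)\Big|\le C\Big(t^{-D}+\frac{t^3}N\Big),$$
$$\mathbb E\Big|\frac1t\sum_{j=1}^N\big(\varphi(V_j(t))-\varphi(v_j)\big)-\int\varphi\,\mathrm{LB}(f)\Big|\le C\Big(\frac1t+\frac{t^3}N\Big)^{1/2}.$$

In Theorems 3 and 4, $W$ is real analytic with $W_k\ge0$, and $f=M$ is the standard Gaussian. Any other temperature reduces to this one by scaling. Let $\mathbb E_G$ be expectation under the invariant Gibbs measure, whose density is proportional to
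$$\exp\Big(-\frac1{2N}\sum_{j,l}W(x_j-x_l)\Big)\prod_jM(v_j).$$
The predicted diffusion matrix of a tagged particle is $A(v)=\int B(v,v_*)M(v_*)dv_*$.

**Theorem 3 (tagged particle).** Let $\varphi,\psi$ have bounded first and second derivatives. If $t\to\infty$ and $t/N^{1/3}\to0$, then
$$\frac Nt\,\mathbb E_G\big[\psi(v_1)\big(\varphi(V_1(t))-\varphi(v_1)\big)\big]\longrightarrow-\int\nabla\psi\cdot A\nabla\varphi\,M. \tag{1.2}$$

For $W\neq0$ define
$$S=\sum_{k\neq0}\ \sum_{k'\in\mathbb Z^d\cap(0,\infty)k}\frac{|k|^3|k'|^3}{|k+k'|^2}W_kW_{k'}W_{k+k'}^2,\qquad c_W=\frac{\sqrt\pi\,S}{3\sqrt3\sum_k|k|W_k^2}.$$
Then $c_W>0$ as soon as $W_kW_{2k}>0$ for some $k$.

**Theorem 4 (failure at $N^{1/3}$).** There are $C,\beta_0>0$, depending only on $W$, with the following property. Take the potential $\beta W$ with $0<\beta\le\beta_0$. Let $t=\tau N^{1/3}$, where $\tau>0$ is fixed and $\delta:=\beta\tau^{3/2}\le1$. Then
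$$\limsup_{N\to\infty}\ \frac{\mathbb E_G|V_1(t)-v_1|^2}{\frac{2t}N\int\operatorname{tr}A\;M}\le1-c_W\delta^2+C(\delta^3+\beta). \tag{1.3}$$
If $c_W>0$, then for every sufficiently small $\beta$ there is an interval of values of $\tau$ for which (1.2) is false for some $\varphi=\psi\in C_c^\infty$.

Small $\beta$ is the high-temperature regime of [DS]. Theorems 3 and 4 therefore answer the question about resonances, for analytic potentials: they are negligible before $N^{1/3}$, and in general they are not negligible at $N^{1/3}$. We make no claim about $t\sim N$ or about large boxes, and we prove sharpness only for the tagged particle.

### Method and credit

We use the idea of Pezzotti and Pulvirenti [PP], who studied semiclassical expansions. The empirical measure solves the Vlasov equation exactly, so one can differentiate it with respect to the initial data and avoid the BBGKY hierarchy. Each derivative solves a linearized Vlasov equation with a source built from lower derivatives. Its size is found by counting distinct particle labels.

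The new step is to count powers of time together with powers of $N$ (Lemma 6). Each distinct label imposes one phase-mixing constraint on the interaction times. The expansion parameter is then exactly $(t^3/N)^{1/2}$.

In Section 4 we invert a random linear operator by bounding a high power of it, as Deng and Hani do for wave turbulence [DH]. The order-dependent cutoffs of Section 6 resemble a device of Gubinelli and Perkowski [GP]. An analogous breakdown of quasilinear theory was argued formally by Laval and Pesme [LP].

## 2. The equation for the fluctuation

Fix $1\le T\le N$. All times lie in $[0,T]$. We put $\beta=1$ except in Theorem 4. There $W$ is replaced by $\beta W$ in Sections 2, 3 and 6, and all constants are uniform for small $\beta$. Set
$$\delta=\beta(T^3/N)^{1/2}.$$
For $p=(k,\eta)\in\mathbb Z^d\times\mathbb R^d$ let
$$w(p)=1+|k|+|\eta|/T,\qquad F(p)=1_{k=0}\hat f(\eta),\qquad\theta(p)=1_{k=0}\langle\eta\rangle^{-2},$$
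where $\langle\eta\rangle^2=1+|\eta|^2$. Note that $\theta(p)\theta(p')\le2\theta(p+p')$.

Let $c_j$ be independent uniform signs, independent of the particles. Define
$$e_j(t,p)=e^{-ik\cdot X_j(t)-i(\eta-kt)\cdot V_j(t)},\qquad m_t=\frac1N\sum_je_j(t,\cdot)-F,\qquad m^c_t=\frac1N\sum_jc_je_j(t,\cdot).$$
The *marked* field $m^c$ will be used only for the tagged particle. Put
$$Q_t(g,h)(k,\eta)=-\sum_{l\ne0}W_l\;l\cdot(\eta-kt)\;g(l,lt)\,h(k-l,\eta-lt).$$
By (1.1), $\partial_te_j=Q_t(m_t,e_j)$. Hence
$$\partial_tm=L_tm+Q_t(m,m),\qquad\partial_tm^c=Q_t(m,m^c), \tag{2.1}$$
where $(L_th)(k,\eta)=a_k(\eta-kt)h(k,kt)$ and $a_k(\eta)=-W_k\,k\cdot\eta\,\hat f(\eta)$, with $a_0=0$.

**Lemma 5 (linear Landau damping).** The propagator of $L_t$ is
$$(U(t,s)h)(k,\eta)=h(k,\eta)+\int_s^tG_k(\eta-kr,t-r)\,h(k,kr)\,dr, \tag{2.2}$$
with $|G_k(\zeta,u)|\le C_D|k||W_k|\langle\zeta\rangle^{-D}$ for every $D$.

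*Proof.* Let $K_k(u)=a_k(ku)$ for $u\ge0$, and let $R_k=K_k+K_k*R_k$ be its resolvent. Solving the Volterra equation for $h_t(k,kt)$ gives (2.2) with
$$G_k(\zeta,u)=a_k(\zeta)+\int_0^ua_k(\zeta-ku')R_k(u')\,du'. \tag{2.3}$$
The Paley–Wiener theorem [GLS, Chapter 2] says that $K\in L^1(\mathbb R_+)$ has an integrable resolvent if $1-\int Ke^{i\omega u}du\ne0$ for $\operatorname{Im}\omega\ge0$. For $K_k$ this is the stability assumption. For large $k$, the Neumann series gives $\|R_k\|_1\le2\|K_k\|_1$.

Multiplication by $u$ is a derivation for convolution, so
$$uR_k=(\delta_0+R_k)*(\delta_0+R_k)*(uK_k).$$
By induction, $\|\langle u\rangle^DR_k\|_1\le C_D|k|^{-D}$ for all $D$. Insert this in (2.3). ∎

## 3. The graph bound

Put $\mathcal Q(g,h)_t=\int_0^tU(t,s)Q_s(g_s,h_s)ds$, and define
$$m^{(0)}_t=U(t,0)m_0,\qquad m^{(n)}=\sum_{i+j=n-1}\mathcal Q(m^{(i)},m^{(j)}).$$
Then $m=m^{(0)}+\mathcal Q(m,m)$. The $m^{(n)}$ are the Taylor terms of the Vlasov flow with respect to its initial datum. Each is a sum over binary trees with $n$ *branchings* and $n+1$ *leaves* carrying $m_0$.

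We use two variants. A *marked tree* arises by iterating $m_t^c=m^c_0+\int_0^tQ_s(m_s,m^c_s)ds$ and expanding $m$. Its rightmost leaf carries $m_0^c$, and there is no $U$ on the path to that leaf. In an *input tree*, one factor $m^{(0)}$ is replaced by a deterministic function $h_t(p)$.

A *diagram* is a tree together with a choice of one of the two terms of (2.2) for each $U$. We call the integral term a *screening*. Branchings and screenings are *interactions*. An interaction $e$ has a time $t_e$ and a wave vector $k_e\ne0$. Write $q_e=(k_e,k_et_e)$.

Evaluate a diagram at $p$, and follow the arguments from the root to the leaves. This decomposes the diagram into *lines*:

* The first line starts with argument $p$.
* At a branching $e$, the current line continues with its argument decreased by $q_e$. A new line starts with argument $q_e$.
* At a screening $e$, the argument of the current line is decreased by $q_e$ and that line ends. A new line starts with argument $q_e$.

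Let $p_\ell$ be the final argument of the line $\ell$. With lines as vertices and interactions as edges, we obtain a tree. Each $q_e$ occurs in exactly two of the $p_\ell$, with opposite signs.

Every argument has $w$-weight at most $P=w(p)+2\sum_e|k_e|$. The integrand is therefore a product of the following factors:

* for each branching, a factor of modulus at most $|k_e||W_{k_e}|\,TP$;
* for each line $\ell$ ending in a screening $e$, a factor of modulus at most $C|k_e||W_{k_e}|\theta(p_\ell)$;
* for each other line, its leaf evaluated at $p_\ell$.

In this section expectations are under the product measure. The expectation of a product of leaves is a sum, over partitions of the leaves, of products of block cumulants. Singletons contribute zero. By the Leonov–Shiryaev formula, the joint cumulant of several diagrams is the same sum restricted to partitions that connect the diagrams.

**Lemma 6.** Take $q$ ordinary or marked diagrams, evaluated at arguments of weight at most $w_*$. Suppose they have $n$ branchings, $g$ screenings and $r=n+q$ leaves in total. Their time integrals may carry any deterministic weight of modulus at most one. Then a connecting partition with $b$ blocks contributes at most
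$$C_{n,q}\,\beta^{n+g}\,w_*^n\;T^n\,T^{\,n-b+1}\,N^{b-r}. \tag{3.1}$$
The factor $T^{n-b+1}$ is the volume of $n-b+1$ *free* time variables. If the weight confines a free time to a shorter interval, its factor $T$ may be replaced by the length of that interval. If $W$ is analytic, then $C_{n,2}\le(Cn)^{Cn}$ for $n\geq1$.

*Proof.* The cumulant of a block $B$ with $|B|\ge2$ is $N^{1-|B|}$ times the joint cumulant of the variables $e_1(0,p_\ell)$, $\ell\in B$. For a marked leaf, the variable is multiplied by $c_1$. Each joint moment of these variables is either zero or $F$ evaluated at the sum of their arguments. Hence the block cumulant is at most
$$(C|B|)^{C|B|}N^{1-|B|}\theta(p_B),\qquad p_B=\sum_{\ell\in B}p_\ell .$$

Identify the lines whose leaves lie in the same block. This gives a connected multigraph with $b+g$ vertices and $n+g$ edges. Each vertex carries a factor $\theta$.

Choose a spanning tree and a root vertex, and bound the root's factor by one. If $e$ is a tree edge at the root, then $t_e$ now occurs in only one factor $\theta$, at the other endpoint of $e$. Integrating in $t_e$ removes that factor, because
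$$\int_{\mathbb R}\langle\zeta\pm k_et_e\rangle^{-2}dt_e\le\pi\qquad\text{for all }\zeta .$$
Continue outwards along the spanning tree. This integrates $b+g-1$ times at bounded cost and leaves $n-b+1$ free times. The branchings contribute $T^n$, and the blocks contribute $N^{b-r}$.

It remains to sum $\prod_e|k_e||W_{k_e}|\,(1+2\sum_e|k_e|)^n$ over the wave vectors. This converges because $W$ is smooth. For analytic $W$, use $x^n\le n!\,\alpha^{-n}e^{\alpha x}$ with small $\alpha$, and $g\le2n+q$. ∎

A contributing partition has $2b\le r$. Connectedness gives $r-b\ge q-1$, that is, $b\le n+1$. The powers of $T$ and $N$ in (3.1) equal
$$T^{q-2}N^{1-q}\,(T^3/N)^{n+1-b}\,T^{-(r-2b)}. \tag{3.2}$$
For $q=2$, the bound (3.1) can also be written as
$$C_{n,2}\,\beta^gw_*^n\,N^{-1}\delta^n\,(T/N)^{r/2-b}. \tag{3.3}$$

Marked diagrams have mean zero. So do ordinary diagrams evaluated at $k\ne0$, since $\sum_\ell p_\ell=p$ and each $\theta$ forces a zero wave vector. Thus, for $\beta=1$ and $\delta\le1$,
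$$\|m_t^{(n)}(p)\|_{L^2}\le C_n\delta^nw(p)^n\times\begin{cases}N^{-1/2},&k\ne0,\\1,&k=0.\end{cases} \tag{3.4}$$
For $k=0$ we bounded the mean by (3.2) with $q=1$.

The same proof applies to an input tree $\mathcal T[h]$ with $n$ branchings:
$$|h_s(p)|\le w(p)^a\ \text{ for all }s,p\quad\Longrightarrow\quad\|\mathcal T[h]_t(p)\|_{L^2}\le C_{n,a}\delta^nw(p)^{n+a}. \tag{3.5}$$
Indeed, in the second moment merge the two input lines into one root vertex, which carries no $\theta$. The graph is then connected for every partition of the $2n$ random leaves. With $b\le n$ blocks there are $2n-b$ free times. The resulting power is $T^{4n-b}N^{b-2n}\le(T^3/N)^n$.

## 4. The remainder away from equilibrium

In Sections 4 and 5, $T\le N^{1/3-\gamma}$, so $\delta\le N^{-3\gamma/2}$. We may take $N$ large.

We may also assume that $f$ is supported in $|v|\le N$. A smooth normalized truncation changes every Schwartz seminorm by $O(N^{-D})$, for every $D$. By a Neumann series, Lemma 5 holds uniformly for the truncations. The law of the data changes by $O(N^{-D})$ in total variation, and $\int\varphi\,\mathrm{LB}(f)$ changes by $O(N^{-D})$. The observables in Theorems 1 and 2 are bounded by $CN$, so these changes are harmless.

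**Proposition 7.** For every $D$ there are $n_0\ge1$ and $a_*$ such that, with probability at least $1-N^{-D}$,
$$\Big|m_t(p)-\sum_{n\le n_0}m^{(n)}_t(p)\Big|\le N^{-D}w(p)^{a_*}\qquad\text{for all }t\le T\text{ and all }p .$$

*Proof.* Write $|h|_a=\sup_pw(p)^{-a}|h(p)|$ and $\|h\|_a=\sup_{t\le t_*}|h_t|_a$. All estimates below hold simultaneously for all $t_*\le T$.

The operators $L_t$ and $U(t,s)$ are uniformly bounded for each norm $|\cdot|_a$. The first argument of $Q_t$ is evaluated only at $(l,lt)$, against the rapidly decreasing $W_l$. So for all $a,a'\ge0$,
$$|\mathcal Q(g,h)_t|_{a+1}\le CT\int_0^t|g_s|_{a'}|h_s|_a\,ds,\qquad\|\partial_t\mathcal Q(g,h)\|_{a+1}\le CT^2\|g\|_{a'}\|h\|_a. \tag{4.1}$$
The exponents $c_0,c_1$, and a generic exponent $c$, will depend only on $d$ and $D$. Other constants are absorbed into an extra factor $N$.

*Step 1: sampling.* Call $h$ *band-limited* if each $h(k,\cdot)$ has Fourier support in $|v|\le2N$. The forces are bounded, so $m_t$ is band-limited. Both $U$ and $Q$ preserve this property.

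Let $\Gamma=\mathbb Z^d\times(2N)^{-1}\mathbb Z^d$. By Poisson summation, there is a fixed Schwartz function $\chi$ such that every polynomially bounded band-limited $h$ satisfies
$$h(k,\eta)=\sum_{\eta'\in(2N)^{-1}\mathbb Z^d}h(k,\eta')\,\chi(2N(\eta-\eta')). \tag{4.2}$$
In particular, $|h|_a\le C_a\sup_\Gamma w^{-a}|h|$. Also $\sum_\Gamma w^{-2d-1}\le CN^{2d}$.

By (3.4), $\mathbb E\int_0^T|m_t^{(n)}|_{n_0+d+1}^2dt\le N^c\delta^{2n}$ for $n\le n_0$. Apply Markov's inequality, and then use (4.1) in the recursion for $m^{(n)}$. Recall that $\delta\ge N^{-1/2}$ and $|m^{(0)}|\le C$. Outside an event of probability $N^{-D-1}$, we obtain
$$\|m^{(n)}\|_{a_0}\le N^{c_0}\delta^n\quad(n\le n_0),\qquad a_0=n_0+d+2. \tag{4.3}$$

Put $\bar m=\sum_{n\le n_0}m^{(n)}$, $z=m-\bar m$ and $\mathcal Bg=\mathcal Q(\bar m,g)+\mathcal Q(g,\bar m)$. Then
$$z=\varrho+\mathcal Bz+\mathcal Q(z,z),\qquad\varrho=\sum_{i,j\le n_0,\ i+j\ge n_0}\mathcal Q(m^{(i)},m^{(j)}). \tag{4.4}$$
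When (4.3) holds and $a\ge a_0$,
$$\|\varrho\|_{a_0+1}\le N^c\delta^{n_0},\qquad\|\mathcal Bg\|_{a+1}+\|\partial_t\mathcal Bg\|_{a+1}\le N^c\|g\|_a. \tag{4.5}$$

*Step 2: a high power of $\mathcal B$ is small.* Fix $J\ge1$ and $a\ge a_0$, and put $a_1=J(n_0+1)+4d+4$. We claim that, outside a further event of probability $N^{-D-1}$,
$$\|\mathcal B^{J+2}g\|_{a+a_1}\le N^{c_1}\delta^J\|g\|_a\qquad\text{for every band-limited }g. \tag{4.6}$$

For $r\in[0,T]$ and $p'=(k',\eta')\in\Gamma$, consider the deterministic function
$$h_s^{r,p'}(k,\eta)=1_{s>r}\,1_{k=k'}\,\chi(2N(\eta-\eta')).$$
With $a'=a+2d+2$, it satisfies $|h_s^{r,p'}|_{a'}\le Cw(p')^{-a'}$. The function $\mathcal B^Jh^{r,p'}$ is a finite sum of input trees with between $J$ and $J(n_0+1)$ branchings. By (3.5), the random variable
$$Z=\int_0^T\!\!\int_0^T\sum_{p,p'\in\Gamma}\frac{w(p')^{a+1}}{w(p)^{a+a_1-1}}\,\big|(\mathcal B^Jh^{r,p'})_t(p)\big|\,dr\,dt$$
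has $\mathbb EZ\le CT^2N^{4d}\delta^J$.

Now let $h=\mathcal Bg$. It vanishes at time zero, so (4.2) gives, for $s\le t_*$,
$$h_s=\int_0^{t_*}\sum_{p'\in\Gamma}\partial_rh_r(p')\,h_s^{r,p'}\,dr .$$
By linearity, causality, (4.5) and sampling,
$$\int_0^{t_*}|(\mathcal B^Jh)_t|_{a+a_1-1}\,dt\le N^cZ\|g\|_a .$$
Apply $\mathcal B$ once more, using the first bound in (4.1). Markov's inequality for $Z$ then gives (4.6).

*Step 3: bootstrap.* Choose $J$ so that $N^{c_1}\delta^J\le N^{-1}$. Iterating (4.4) gives
$$z=\mathcal B^{J+2}z+\sum_{j\le J+1}\mathcal B^j\big(\varrho+\mathcal Q(z,z)\big).$$
Hence, for any fixed $a_*$,
$$\|z\|_{a+a_1}\le N^{-1}\|z\|_a+N^{c_2}\big(\delta^{n_0}+\|z\|_{a_*}\|z\|_a\big), \tag{4.7}$$
where $c_2$ depends only on $d,D,J$.

Put $D'=D+c_2+2$. Choose $n_0$ and an integer $I$ such that
$$N^{c_2}\delta^{n_0}\le N^{-D'},\qquad (2/N)^IN^{c_0+1}\le N^{-D'}.$$
Set $a_*=a_0+Ia_1$. With probability at least $1-N^{-D}$, (4.3) holds and (4.7) holds for $a=a_0,a_0+a_1,\dots,a_*-a_1$.

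On this event $\|z\|_{a_0}\le N^{c_0+1}$, since $|m|\le2$. Applying (4.7) $I$ times shows that
$$\|z\|_{a_*}\le N^{-c_2-1}\quad\Longrightarrow\quad\|z\|_{a_*}\le3N^{-D'}.$$
The norm $\|z\|_{a_*}$ is continuous in $t_*$ by (4.1), and it vanishes at $t_*=0$. So the improved bound holds at $t_*=T$. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** By Fourier inversion, it suffices to bound the cumulants of variables $m_t(k,kt+\eta)$, with polynomial dependence on $(k,\eta)$. Note that $w(k,kt+\eta)\le1+2|k|+|\eta|$.

By (3.2), the cumulants of $\bar m$ satisfy the required bound. In particular, all moments of $\bar m$ are bounded uniformly in $N$, up to powers of $w$. Proposition 7, Hölder's inequality and $|m|\le2$ then give
$$\|m_t(p)-\bar m_t(p)\|_{L^q}\le CN^{-D/(2q)}w(p)^C.$$
Take $D=2q^2$ and use multilinearity of cumulants. ∎

**Proof of Theorem 2.** Take $T$ to be the final time. Write $\varphi(v)=\int\tilde\varphi(\eta)e^{-i\eta\cdot v}d\eta$. By (2.1),
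$$\mathcal J_t:=\frac d{dt}\sum_j\varphi(V_j)=-N\sum_kW_k\int\tilde\varphi(\eta)\,k\cdot\eta\;m_t(k,kt)\,m_t(-k,\eta-kt)\,d\eta .$$
Let $\mathcal J^0_t$ be the same expression with $m^{(0)}$ in place of $m$.

Use (3.4) and Proposition 7 with $D=4$. On the exceptional event, use the deterministic bound $|m-m^{(0)}-m^{(1)}|\le CT^2w$. For $k\ne0$ this gives
$$\|(m-m^{(0)}-m^{(1)})_t(p)\|_{L^2}\le CN^{-1/2}\delta^2w(p)^C .$$
A covariance of $m^{(0)}$ with $m^{(1)}$ involves three leaves. By (3.3), it is $O(N^{-1}\delta\sqrt{T/N})=O(N^{-1}\delta^2)$, up to powers of $w$. Therefore
$$|\mathbb E(\mathcal J_t-\mathcal J^0_t)|\le C\delta^2,\qquad\mathbb E|\mathcal J_t-\mathcal J_t^0|\le C\delta. \tag{5.1}$$

It remains to carry out the classical dressed-particle computation. For $k\ne0$, (2.2) gives
$$m_t^{(0)}(k,kt+\eta)=\frac1N\sum_je^{-ik\cdot(x_j+tv_j)}\Psi_k(t,\eta,v_j), \tag{5.2}$$
$$\Psi_k(t,\eta,v)=e^{-i\eta\cdot v}+\int_0^tG_k(\eta+ku,u)e^{iuk\cdot v}du .$$
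By Lemma 5, $\Psi_k$ and its first two $v$-derivatives are $O(\langle\eta\rangle^C)$. By (2.3), up to an error $O(\langle\eta\rangle^{D+1}\langle t\rangle^{-D})$, $\Psi_k$ equals
$$\Psi_k(\infty,\eta,v)=e^{-i\eta\cdot v}-\frac{W_k}{\varepsilon_k(k\cdot v)}\int\frac{e^{-i\eta\cdot v_*}\,k\cdot\nabla f(v_*)}{k\cdot(v-v_*)+i0}\,dv_* .$$
In particular, $\Psi_k(\infty,0,v)=1/\varepsilon_k(k\cdot v)$.

Since $\mathcal J^0$ is real and $\varepsilon_{-k}(-\omega)=\overline{\varepsilon_k(\omega)}$ for real $\omega$, the mean $\mathbb E\mathcal J^0_t$ equals, up to $O(\langle t\rangle^{-D})$,
$$\sum_kW_k\operatorname{Im}\Big[\int\frac{f\,k\cdot\nabla\varphi}{\varepsilon_k(k\cdot v)}dv+W_k\iint\frac{f(v)\,k\cdot\nabla\varphi(v_*)\;k\cdot\nabla f(v_*)}{|\varepsilon_k(k\cdot v)|^2\,(k\cdot(v_*-v)+i0)}\,dv\,dv_*\Big].$$
Use $\operatorname{Im}(x+i0)^{-1}=-\pi\delta_0(x)$, both in $\varepsilon_k$ and in the second term. Then exchange $v$ and $v_*$ in the second term. The result is
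$$\iint\nabla\varphi(v)\cdot B(v,v_*)\big(f(v)\nabla f(v_*)-f(v_*)\nabla f(v)\big)\,dv\,dv_*=\int\varphi\,\mathrm{LB}(f).$$
With (5.1), this proves the first estimate.

Two variables (5.2), at times $t$ and $s$, have zero covariance unless their wave vectors are opposite. In that case, two integrations by parts in $v$ bound the covariance by $N^{-1}\langle t-s\rangle^{-2}$ times a polynomial in the $\eta$'s. Fourth cumulants are $O(N^{-3})$. Hence
$$|\operatorname{Cov}(\mathcal J_t^0,\mathcal J^0_s)|\le C(\langle t-s\rangle^{-2}+N^{-1}),$$
and $T^{-1}\int_0^T\mathcal J^0_t\,dt$ has variance $O(1/T)$. With (5.1), this proves the second estimate. ∎

## 6. A convergent expansion at equilibrium

From now on $f=M$, and $W$ is analytic with $W_k\ge0$.

The Maxwellian is stable. For $\operatorname{Im}\omega>0$,
$$\varepsilon_k(\omega)=1+W_k\int\frac{(k\cdot v)^2}{(k\cdot v)^2-\omega^2}M\,dv$$
is either non-real or at least one. For real $\omega\ne0$ it is non-real unless $W_k=0$, and $\varepsilon_k(0)=1+W_k$.

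The density of the Gibbs measure with respect to the product measure is
$$\mathcal Z_N^{-1}\exp\Big(-\frac\beta2\sum_kW_k\,N|m_0(k,0)|^2\Big)\le e^{\beta W(0)/2}. \tag{6.1}$$
The inequality follows from Jensen's inequality for $\mathcal Z_N$.

Let $\Lambda h=i\nabla_\eta h(0,0)$, so that $\Lambda m_t^c=N^{-1}\sum_jc_jV_j(t)$. Put
$$Y=\Lambda m^c_T-\Lambda m_0^c,\qquad\sigma=\delta/T=\beta\sqrt{T/N}.$$
Averaging over the signs gives $N\,\mathbb E_G|Y|^2=\mathbb E_G|V_1(T)-v_1|^2$.

For $n\ge1$, let $A_n$ be $\Lambda$ applied to the sum of all marked trees with $n$ branchings at time $T$. At the root argument $(0,\eta)$, the first branching has the factor $-W_l\,l\cdot\eta$. So $\Lambda$ replaces it by $-ilW_l$ and sets $\eta=0$ elsewhere. This saves one factor $T$ per diagram in Lemma 6. In particular, $\sqrt N\|A_n\|_{L^2}\le C_n\sigma\delta^{n-1}$.

We now need a remainder bound that does not lose any power of $N$.

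**Proposition 8.** If $\delta\le1$, then $\sqrt N\,\|Y-A_1-A_2-A_3\|_{L^2(G)}\le C\sigma\delta^3$.

*Proof.* For $s\le s_n\le\dots\le s_1\le T$, define $Y_n(s;s_1,\dots,s_n)$ as follows. Take a marked tree with $n$ branchings, and assign the times $s_1,\dots,s_n$ to its branchings so that they decrease away from the root. Start the tree at time $s$, so that its leaves are $U(\cdot,s)m_s$ and $m_s^c$. Apply $\Lambda$, and sum over the $n!$ choices of tree and assignment. Also put $Y_0(s)=\Lambda m_s^c$.

By (2.1), $\partial_s[U(t,s)m_s]=U(t,s)Q_s(m_s,m_s)$. Leibniz's rule therefore gives
$$\partial_sY_n(s;s_1,\dots,s_n)=Y_{n+1}(s;s_1,\dots,s_n,s).$$

Define cutoffs by $\lambda_j=1$ for $j\le3$, and $\lambda_j(u)=(1-2^ju/T)_+$ for $j\ge4$. Write $\Pi_n=\prod_{j\le n}\lambda_j(s_j-s)$. With integrals over $s<s_n<\dots<s_1<T$, set
$$\tilde A_n(s)=\int\Pi_nY_n,\qquad H_n(s)=\int(\partial_s\Pi_n)Y_n,\qquad B_{n+1}(s)=\int\Pi_n\,\partial_sY_n .$$
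Since $\lambda_n(0)=1$, we have $\tilde A_n'=-B_n+B_{n+1}+H_n$, with $B_0=0$. Moreover:

* $\tilde A_n(T)=0$ for $n\ge1$;
* $\tilde A_n(0)=A_n$ for $n=1,2,3$;
* $H_n=0$ for $n\le3$.

Summing over $n\le n_*$ and integrating in $s$ gives the exact identity
$$Y-A_1-A_2-A_3=\sum_{n=4}^{n_*}\Big(\tilde A_n(0)+\int_0^TH_n(s)\,ds\Big)+\int_0^TB_{n_*+1}(s)\,ds. \tag{6.2}$$

The bounds $|m_s|,|m_s^c|\le2$ and the analyticity of $W$ give $|Y_{n+1}|\le(CnT)^{Cn}$. The support of $\Pi_n$ has volume at most $T^n2^{6-n(n+1)/2}$. So, for fixed $N$ and $T$, the last term of (6.2) tends to zero uniformly as $n_*\to\infty$.

We estimate the other terms using stationarity. The substitution $h(k,\eta)\mapsto h(k,\eta+ks)$ turns $Q_t$ and $L_t$ into $Q_{t-s}$ and $L_{t-s}$. It turns $(m_s,m^c_s)$ into the time-zero fields of the configuration at time $s$, and that configuration has the Gibbs law. By (6.1), Lemma 6 therefore bounds the second moments of $\tilde A_n(0)$ and $H_n(s)$.

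The weights $\Pi_n$ and $2^{-n-1}T\partial_s\Pi_n$ have modulus at most one. Both vanish unless $s_j-s\le2^{-j}T$ for $4\le j\le n$.

In a second moment there are $2n$ branchings and at most $n+1$ blocks, hence at least $n$ free times. Each screening lies directly below some branching and occurs earlier than it. There are at most two such screenings for each branching. Thus the first $\lfloor n/12\rfloor$ branchings of the two diagrams, with their screenings, account for at most $n/2$ time variables.

For $n\ge36$, all other times lie in $[s,s+2^{-n/12}T]$, and at least $n/2$ of them are free. The second moment therefore gains a factor $2^{-n^2/24}$.

There are at most $(Cn)^{Cn}$ diagrams and partitions. By (3.3), for all $n\ge4$,
$$\sqrt N\Big(\|\tilde A_n(0)\|_{L^2(G)}+\int_0^T\|H_n(s)\|_{L^2(G)}ds\Big)\le(Cn)^{Cn}2^{-n^2/48}\,\sigma\delta^{n-1}.$$
The sum over $n\ge4$ is at most $C\sigma\delta^3$. ∎

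## 7. Proof of Theorem 3

Take $T=t$, so that $\delta\to0$. We have $A_1=N^{-1}\sum_jc_jy_j$, where by (5.2)
$$y_1=\frac1N\sum_j\sum_ke^{ik\cdot(x_1-x_j)}b_k(v_1,v_j),$$
$$b_k(v,v_*)=-ikW_k\Big(\frac1{\varepsilon_k(k\cdot v_*)}\int_0^Te^{isk\cdot(v-v_*)}ds+O(1)\Big).$$
Proposition 8 and averaging over the signs give
$$\|V_1(T)-v_1-y_1\|_{L^2(G)}\le C\sigma\delta=o(\sigma). \tag{7.1}$$

Work first under the product measure, conditionally on $(x_1,v_1)$. Each summand in $j$ is $O(T/N)=o(\sigma)$. Those with $j\ge2$ are independent and centered. Since $T^{-1}|\int_0^Te^{is\omega}ds|^2\to2\pi\delta_0(\omega)$, the covariance of $y_1/\sigma$ is uniformly bounded and tends to $2A(v_1)$. The fourth moment of $y_1/\sigma$ is then uniformly bounded too.

We have $\int|b_k(v,v_*)|M(v_*)dv_*\le C_k\log(2+T)$. So the covariance of $y_1/\sigma$ with each $\sqrt Nm_0(k,0)$ tends to zero. By the Lindeberg theorem, $y_1/\sigma$ and any finite family of these Fourier modes converge jointly to independent Gaussian vectors.

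The density (6.1) is bounded. It is approximated in $L^1$, uniformly in $N$, by bounded continuous functions of finitely many modes. With the fourth-moment bound, this gives
$$\sigma^{-2}\,\mathbb E_G\big[(\nabla\psi(v_1)\cdot y_1)(\nabla\varphi(v_1)\cdot y_1)\big]\to2\int\nabla\psi\cdot A\nabla\varphi\,M .$$

Write $\Delta\varphi=\varphi(V_1(T))-\varphi(v_1)$. By (7.1) and Taylor's formula, $\Delta\varphi=\nabla\varphi(v_1)\cdot y_1+o(\sigma)$ in $L^2(G)$, and likewise for $\psi$.

Finally, the map $(x_j,v_j)_j\mapsto(-x_j,v_j)_j$ preserves the Gibbs measure and reverses the flow. So $(v_1,V_1(T))$ has a symmetric law, and
$$\mathbb E_G[\psi(v_1)\Delta\varphi]=-\tfrac12\mathbb E_G[\Delta\psi\,\Delta\varphi]. \tag{7.2}$$
This proves (1.2). ∎

## 8. Proof of Theorem 4

Take $T=\tau N^{1/3}$. We now display the factors $\beta$. Errors $o(1)$ refer to $N\to\infty$ at fixed $\beta$ and $\tau$.

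### Step 1: reduction to pairings

Let $A_n^\circ$ be the part of $A_n$ without screenings. Each screening costs a factor $\beta$ in (3.3). So Proposition 8 and (6.1) give
$$N\mathbb E_G|Y|^2\le N\mathbb E|A_1^\circ+A_2^\circ+A_3^\circ|^2+C\sigma^2(\delta^3+\beta),$$
where $\mathbb E$ is the product expectation.

Let $\mathbb E_2$ denote the sum over partitions into pairs. By (3.3), all other partitions contribute $o(\sigma^2)$. The product $A_1^\circ\cdot A_2^\circ$ has five leaves, so it admits no pairing. Hence
$$N\mathbb E_G|Y|^2\le N\mathbb E_2|A_1^\circ|^2+N\mathbb E_2\big[|A_2^\circ|^2+2A_1^\circ\cdot A_3^\circ\big]+\sigma^2\big(C\delta^3+C\beta+o(1)\big). \tag{8.1}$$

Write $\xi=m_0$ and $\xi^c=m_0^c$. The pair expectations are
$$N\mathbb E\,\xi(p)\xi(p')=F(p+p')-F(p)F(p'),\qquad N\mathbb E\,\xi^c(p)\xi^c(p')=F(p+p'),$$
and mixed pairs vanish.

Let $\mathcal D_s$ be the derivation on polynomials in $\xi,\xi^c$ defined by $\mathcal D_s\xi=\beta Q_s(\xi,\xi)$ and $\mathcal D_s\xi^c=\beta Q_s(\xi,\xi^c)$. With $p=(k,kt)$ and $q=(l,ls)$,
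$$\Phi_t:=\mathcal D_t\Lambda\xi^c=-i\beta\sum_kkW_k\,\xi(p)\xi^c(-p),$$
$$\mathcal D_s\Phi_t=-i\beta^2\sum_{k,l}k\,(k\cdot l)W_kW_l\,(t-s)\;\xi(q)\big[\xi(p)\xi^c(-p-q)-\xi(p-q)\xi^c(-p)\big]. \tag{8.2}$$
With all times in $[0,T]$,
$$A_1^\circ=\int\Phi_t,\qquad A_2^\circ=\int_{s<t}\mathcal D_s\Phi_t,\qquad A_3^\circ=\int_{s'<s<t}\mathcal D_{s'}\mathcal D_s\Phi_t .$$
Since $\hat M(\eta)=e^{-|\eta|^2/2}$,
$$N\mathbb E_2|A_1^\circ|^2=\frac{\beta^2}N\sum_k|k|^2W_k^2\iint e^{-|k|^2(t-t')^2}dt\,dt'=\sigma^2\Big(\sqrt\pi\sum_k|k|W_k^2+o(1)\Big). \tag{8.3}$$

### Step 2: integration by parts

By symmetry, $|A_2^\circ|^2=2\int_{s'<s<t,\ s'<t'}\mathcal D_s\Phi_t\cdot\mathcal D_{s'}\Phi_{t'}$. Leibniz's rule then gives
$$|A_2^\circ|^2+2A_1^\circ\cdot A_3^\circ=2\int_{s'<s<t,\ t'\in[0,T]}\mathcal D_{s'}\big(\Phi_{t'}\cdot\mathcal D_s\Phi_t\big)-2\int_{t'<s'<s<t}\mathcal D_s\Phi_t\cdot\mathcal D_{s'}\Phi_{t'}. \tag{8.4}$$

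After multiplication by $N$, Lemma 6 bounds each pairing here by $C\sigma^2\delta^2$. That estimate uses two branching factors of size $T$. If one of them can be absorbed by a Gaussian $\hat M$, leaving the factor $\theta$ intact, the same proof gives $C\sigma^2\delta^2/T$. We call such terms *negligible*.

The first integral in (8.4) is negligible. To see this, note that $\mathcal D_{s'}$ selects a factor with argument $p_i=(k_i,\eta_i)$ and shifts it to $p_i-q'$, where $q'=(l',l's')$. It also multiplies by $-\beta W_{l'}\,l'\cdot(\eta_i-k_is')\,\xi(q')$. There are two cases.

*The shifted factor is paired with $\xi(q')$.* We obtain $l'\cdot(\eta_i-k_is')F(p_i)=O(|l'|\theta(p_i))$, which is negligible.

*The shifted factor is paired with another factor, with argument $p_j$.* Group this term with the one in which $\mathcal D_{s'}$ selects $j$ and the pairs are the same. The parts containing $F(p_i+p_j-q')$ force $k_i+k_j=l'$. They add up to
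$$l'\cdot\zeta\,\hat M(\zeta),\qquad\zeta=\eta_i+\eta_j-l's'.$$
The subtracted part $l'\cdot(\eta_i-k_is')F(p_i-q')F(p_j)$, when present, forces $k_i=l'$. Its linear factor is then absorbed by $F(p_i-q')$. The same holds with $i$ and $j$ exchanged. The total is $O(|l'|\theta(p_i+p_j-q'))$, which is negligible.

### Step 3: the echo

Consider the second integral in (8.4), where $t'<s'<s<t$. Use primes for the variables of $\mathcal D_{s'}\Phi_{t'}$. Call the two terms in the bracket of (8.2) type I and type II. The two marked factors must be paired with each other. Three kinds of pairing can be discarded.

* Suppose the two unmarked factors of $\mathcal D_s\Phi_t$ are paired together. In type II this gives zero, because $k,l\ne0$. In type I it gives a Gaussian in $t-s$, so it is negligible.
* Suppose both terms are of type II. The marked pair gives a Gaussian in $t-t'\ge t-s$, so this is negligible.
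* Suppose $\xi(p)$ is paired with $\xi(p')$ or $\xi(q')$, or $\xi(p')$ is paired with $\xi(q)$. This gives a Gaussian in a time difference that is at least $t-s$ or at least $s'-t'$. So it is negligible.

Exactly two pairings remain:

* Types (I, II), with pairs $(q,q')$ and $(p,\,p'-q')$.
* Types (II, I), with pairs $(q,q')$ and $(p-q,\,p')$.

In both, $l'=-l$ and $l=\pm\nu$, where $\nu=k+k'\neq0$. They give the same contribution to $\mathbb E_2[\mathcal D_s\Phi_t\cdot\mathcal D_{s'}\Phi_{t'}]$, namely
$$\frac{\beta^4}{N^3}\sum_{k,k'}(k\cdot k')(k\cdot\nu)(k'\cdot\nu)\,W_kW_{k'}W_\nu^2\;I_{k,k'},$$
where
$$I_{k,k'}=(t-s)(s'-t')\,\hat M(\nu(s-s'))\,\hat M(kt+k't'-\nu s)\,\hat M(kt+k't'-\nu s').$$
The time integral of $I_{k,k'}$ is $O(T^4)$, uniformly in $k,k'$. We may therefore take limits term by term.

If $k'$ is not a positive multiple of $k$, then
$$|kt+k't'-\nu s|=|k(t-s)-k'(s-t')|\ge c_{k,k'}(t-t'),$$
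and the integral is $o(T^4)$.

If $k'$ is a positive multiple of $k$, then $s$ and $s'$ concentrate within $O(1)$ of the echo time $s_*=(|k|t+|k'|t')/|\nu|$. At that time,
$$(t-s_*)(s_*-t')=\frac{|k||k'|}{|\nu|^2}(t-t')^2 .$$
Put $x=|\nu|(s-s_*)$ and $y=|\nu|(s'-s_*)$, and use
$$\iint_{y<x}e^{-(x^2+y^2-xy)}dx\,dy=\frac\pi{\sqrt3},\qquad\iint_{t'<t}(t-t')^2dt\,dt'=\frac{T^4}{12}.$$
We obtain
$$\int_{t'<s'<s<t}I_{k,k'}=\frac{\pi\,|k||k'|}{12\sqrt3\,|\nu|^4}\,T^4+o(T^4).$$
There are two pairings, and (8.4) carries the factor $-2$. Since $\beta^4T^4/N^2=\sigma^2\delta^2$,
$$N\mathbb E_2\big[|A_2^\circ|^2+2A_1^\circ\cdot A_3^\circ\big]=-\sigma^2\delta^2\Big(\frac{\pi S}{3\sqrt3}+o(1)\Big). \tag{8.5}$$

### Step 4: conclusion

Since $\varepsilon_k=1+O(\beta)$ uniformly,
$$\frac{2T}N\int\operatorname{tr}A\;M=\sigma^2\sqrt\pi\sum_k|k|W_k^2\;(1+O(\beta)).$$
Together with (8.1), (8.3) and (8.5), this proves (1.3).

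Suppose $c_W>0$. Fix a compact interval of small positive values of $\delta$. For all sufficiently small $\beta$, the right side of (1.3) is strictly below one on that interval.

Choose smooth, compactly supported, 1-Lipschitz maps $\phi_R:\mathbb R^d\to\mathbb R^d$ that equal the identity on $|v|\le R$. If (1.2) held with $\varphi=\psi$ equal to each component $\phi_R^a$, then (7.2) would give
$$\liminf_{N\to\infty}\frac N{2T}\mathbb E_G|V_1(T)-v_1|^2\ge\sum_a\int\nabla\phi_R^a\cdot A\nabla\phi_R^a\,M .$$
As $R\to\infty$, the right side tends to $\int\operatorname{tr}A\,M$. This contradicts (1.3). ∎

**Remark.** In [DS] the tagged particle starts independently of the Gibbs bath. This multiplies the initial density by $1+O(N^{-1/2})$ in $L^2(G)$. For bounded $\psi$, it changes the left side of (1.2) by $O(t^{-1/2})$, because $\|\Delta\varphi\|_{L^2(G)}\le C\sqrt{t/N}$. Both the validity and the failure of (1.2) therefore carry over to such initial data.
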